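\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bN}{\mathbb N}
\newcommand{\I}{\mathbb I}
\newcommand{\mc}{\mathcal}
\newcommand{\ft}{\mathfrak t}
\newcommand{\M}{\mathbf M}
\newcommand{\N}{\mathbf N}
\newcommand{\W}{\mathbf W}
\newcommand{\Z}{\mathbf Z}
\newcommand{\sW}{\mathsf W}
\newcommand{\sD}{\mathsf D}
\newcommand{\J}{\mathsf J}
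\newcommand{\e}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\la}{\lambda}
\newcommand{\hf}{\tfrac12}
\newcommand{\Yt}{{}^\imath\mathcal Y}
\newcommand{\eu}{\mathrm{eu}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Coulomb branches and shifted twisted Yangians]{Quantized Coulomb branches of noncotangent type and shifted twisted Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 17B37.}
\keywords{Coulomb branches, twisted Yangians, symplectic singularities}

\begin{abstract}
For every anomaly-free symplectic representation of a connected reductive group, we construct an algebra of difference operators with a basis of monopole operators. We show that it quantizes the Coulomb branch of Braverman--Dhillon--Finkelberg--Raskin--Travkin, and that this Coulomb branch has symplectic singularities. We then prove a precise form of the iCoulomb branch conjecture of Lu--Wang--Weekes for admissible data of all quasi-split ADE types. Modulo an explicit finite $2$-group, the Coulomb branch of an orthosymplectic or hybrid quiver is the normalization of a component of an affine Grassmannian islice. If no gauge group is even orthogonal, the Coulomb branch is that component, and its quantization is the truncated shifted iYangian.
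\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The goal}
To a reductive group $G$ and a symplectic representation $\M$ of cotangent type, Braverman, Finkelberg and Nakajima \cite{BFN18} attached a Poisson variety, the Coulomb branch, together with a quantization. For framed ADE quivers one obtains generalized affine Grassmannian slices and truncated shifted Yangians \cite{BFN19,Wee19}.

Lu, Wang and Weekes introduced twisted versions of the last two objects, associated with a quasi-split Satake diagram $(\I,\tau)$ of type ADE and coweights $\la\ge\mu$. The truncated shifted iYangian (TSTY) $\Yt^\la_\mu$ is the image of the iGKLO homomorphism into a ring of difference operators \cite{LWW1}. The affine Grassmannian islice is the fixed point locus of an involution on a slice, and the iGKLO homomorphism singles out a component $\overline C{}^\la_\mu$ of it \cite{LWW2}. They conjectured \cite[\S1.6]{LWW2} that such a component is normalized by a Coulomb branch, and that TSTY's are (subalgebras of) quantized Coulomb branches.

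The gauge theories in this conjecture have orthogonal and symplectic gauge groups, and are usually not of cotangent type. Their Coulomb branches $\mc M_C(G,\M)$ were defined by sheaf theory in \cite{BDFRT}. In this paper we first give an explicit description and a quantization of $\mc M_C(G,\M)$ for arbitrary $(G,\M)$, and then apply them to the conjecture.

\subsection{Quantized Coulomb branches}
Let $G$ be connected reductive with Weyl group $\sW$, and let $\M$ be a symplectic representation which is anomaly-free; see \eqref{anomaly}. Mass parameters are allowed. We define an algebra $\mc C_\hbar(G,\M)$ of difference operators by residue conditions (Definition \ref{def:C}).

\begin{alphatheorem}[Theorems \ref{thm:basis} and \ref{thm:BDFRT}]\label{A}
The algebra $\mc C_\hbar(G,\M)$ has a basis of dressed monopole operators. It is a flat quantization of $\mc M_C(G,\M)$.
\end{alphatheorem}

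When $\M$ has no invariant Lagrangian subspace, the natural actions of the simple reflections on difference operators satisfy the Coxeter relations only up to signs. The residue conditions involve square roots, which bring in further signs. We show that anomaly cancellation allows all these signs to be chosen consistently. The comparison with \cite{BDFRT} rests on a uniqueness theorem (Theorem \ref{thm:unique}) and uses only formal properties of their construction.

\begin{alphatheorem}[Theorem \ref{thm:symp}]\label{B}
The Coulomb branch $\mc M_C(G,\M)$ is a normal irreducible affine variety with symplectic singularities.
\end{alphatheorem}

\subsection{iCoulomb branches, islices and TSTY's}
In \S\ref{ssec:gauge} we attach a quiver gauge theory $(G,\M)$ to $(\I,\tau,\la,\mu)$ and an \emph{admissible} partition of the $\tau$-fixed nodes into orthogonal and symplectic ones. Write $\la-\mu=\sum\bv_i\alpha_i^\vee$.

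\begin{alphatheorem}[Theorem \ref{thm:islice}]\label{C}
The normalization of $\overline C{}^\la_\mu$ is $\mc M_C(G,\M)/\Sigma$, for the elementary abelian $2$-group $\Sigma$ in \eqref{Sigma}. The TSTY $\Yt^\la_\mu$ is a subalgebra of $\mc C_{\hbar=1}(G,\M)$, and the latter is a finitely generated module over it.
\end{alphatheorem}

\begin{alphatheorem}[Theorem \ref{thm:TSTY}]\label{D}
If $G$ has no even orthogonal factor, then $\overline C{}^\la_\mu\cong\mc M_C(G,\M)$ and $\Yt^\la_\mu\cong\mc C_{\hbar=1}(G,\M)$. This applies to all $\la,\mu$ in type AIII, and in every type whenever $\bv_i$ is even at all $\tau$-fixed nodes.
\end{alphatheorem}

Our gauge groups have the ranks predicted in \cite{LWW2}. The parities of their dimensions and the numbers of massless flavors are fixed in \S\ref{ssec:gauge}, and we do not claim that they always agree with the recipe proposed there. Some pairs $\la,\mu$ have no admissible partition (Remark \ref{rem:examples}), and we prove nothing about those.

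\subsection{Related works}
Teleman \cite{Tel22} gave another construction of classical Coulomb branches of noncotangent type. He described them by Weyl group descent from the maximal torus and by reduction to rank one, and we use both ideas. Our residue conditions are modeled on \cite{GKV97}, and the moving base points in \S\ref{ssec:walls} come from \cite{Web16}. In cotangent type, Theorem \ref{B} is due to Bellamy \cite{Bel23}, whose argument we follow in the last step.

Homomorphisms from shifted iYangians to quantized Coulomb branches of cotangent type were constructed in \cite{SSX25,Wan26}. Shen, Su and Xiong \cite{SSX26} treat quantized Coulomb branches of separated cotangent type, with applications to orthosymplectic quivers. The inclusion in Theorem \ref{C} overlaps with these works and we claim no priority for it. We do not compare their quantization with ours. Coulomb branches of linear orthosymplectic quivers are studied in \cite{FHN}, following predictions in \cite{GW09}. The role of finite groups such as $\Sigma$ was observed in \cite{CHZ17}.

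\subsection{Organization}
Section \ref{sec:quantum} constructs $\mc C_\hbar(G,\M)$ and its basis. Section \ref{sec:classical} identifies the classical limit and proves Theorem \ref{B}. The quiver gauge theories are defined in Section \ref{sec:quivers}, and Theorems \ref{C} and \ref{D} are proved in Section \ref{sec:proofs}.

\section{Quantized Coulomb branches}\label{sec:quantum}

In this section, we define the algebra $\mc C_\hbar(G,\M)$ and establish its monopole basis.

\subsection{Rings of difference operators}
Let $G$ be a connected complex reductive group with maximal torus $T$, cocharacter lattice $\Lambda$ and Weyl group $\sW$. For a root $\alpha$, set $\Lambda^\alpha=\Lambda\cap\ker\alpha$, and note that $\alpha(\Lambda)$ is $\bZ$ or $2\bZ$. Let $T_F$ be a torus, possibly trivial, and let $\M$ be a symplectic representation of $G\times T_F$. Roots and weights are viewed as linear forms on $\ft\oplus\ft_F$.

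Write the multiset of weights of $\M$ which do not vanish on $\ft$ as $\N\sqcup(-\N)$. We call $\N$ a \emph{polarization}. We always assume that $\M$ is \emph{anomaly-free}:
\begin{equation}\label{anomaly}
\sum_{\xi\in\N}\xi(\alpha^\vee)\in2\bZ\qquad\text{for every root }\alpha.
\end{equation}
Modulo $2$ this sum is the Dynkin index of the root subgroup $SL_2$ in $Sp(\M)$. So \eqref{anomaly} says that $\pi_4(G)\to\pi_4(Sp(\M))$ is trivial, which is the condition imposed in \cite{BDFRT}.

We will use repeatedly that an orthogonal irreducible representation has even multiplicity in a symplectic representation.

\begin{lem}\label{lem:parity}
The number $d_\alpha$ of $\xi\in\N$ which are odd multiples of $\alpha/2$ is even. Moreover, $\sum_{\xi\in\N\cap\bQ\alpha}\xi(\nu)$ is even for all $\nu\in\Lambda$.
\end{lem}
\begin{proof}
The reflection $s_\alpha$ permutes the pairs $\{\pm\xi\}$ and preserves the parity of $\xi(\alpha^\vee)$. A fixed pair has $\xi(\alpha^\vee)=0$ or $\xi\in\hf\bZ\alpha$. So \eqref{anomaly} gives the first claim. The weight spaces with weights in $\bQ\alpha$ span a symplectic representation of $SL_2$, so integer multiples of $\alpha$ have even multiplicity. The second claim follows.
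\end{proof}

Let $R=\bC[\ft\oplus\ft_F][\hbar]$ and $F=\Frac R$. Let $\mc D=\bigoplus_{\nu\in\Lambda}F\sD^\nu$, where $\sD^\nu\sD^\kappa=\sD^{\nu+\kappa}$ and $\sD^\nu f(x)=f(x-\hbar\nu)\sD^\nu$. Set
\begin{equation}\label{rem}
r^\nu=\prod_{\substack{\xi\in\N\\0\le k<\xi(\nu)}}\big(\xi-(k+\hf)\hbar\big)\,\sD^\nu,\qquad
\eu_\nu=\prod_{\substack{\alpha\\0\le k<\alpha(\nu)}}(\alpha-k\hbar),\qquad m_\nu=\eu_\nu^{-1}r^\nu .
\end{equation}
Then $r^\nu r^\kappa=p_{\nu,\kappa}r^{\nu+\kappa}$. Here $p_{\nu,\kappa}$ is the product of the factors $\xi-(k+\hf)\hbar$, $\xi\in\N$, for which $k+\hf$ lies both between $0$ and $\xi(\nu)$ and between $\xi(\nu)$ and $\xi(\nu+\kappa)$. The subalgebra $\mc C^T_\hbar=\bigoplus Rr^\nu$ is the quantized Coulomb branch of the torus $T$ \cite[\S4]{BFN18}.

For an integral linear form $\xi$, formal conjugation by $\hbar^{\xi/\hbar}\Gamma(\xi/\hbar+\hf)$ is an automorphism $\gamma_\xi$ of $\mc D$ fixing $F$. It multiplies $\sD^\nu$ by $\prod_{0\le k<\xi(\nu)}(\xi-(k+\hf)\hbar)$ and divides it by $\prod_{\xi(\nu)\le k<0}(\xi-(k+\hf)\hbar)$. Up to signs, its effect on the $r^\nu$ is to replace $-\xi$ by $\xi$ in the polarization. So the choice of $\N$ is immaterial.

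\subsection{The Weyl group action}
The torus $T^\vee=\operatorname{Hom}(\Lambda,\bC^\times)$ acts on $\mc D$ by rescaling the $\sD^\nu$. A \emph{lift} of $\pi\in\sW$ is an automorphism of $\mc D$ which acts on $F$ by $\pi$ and sends each $r^\nu$ to a constant multiple of $r^{\pi\nu}$. Two lifts of $\pi$ differ by an element of $T^\vee$. Composing the obvious action of $\pi$ with suitable $\gamma_\xi$ gives a lift whose constants are all $\pm1$.

An action of $\sW$ by lifts is \emph{normalized} if $s_\alpha(r^\nu)=r^\nu$ for all roots $\alpha$ and all $\nu\in\Lambda^\alpha$. By conjugation it suffices to check this for simple roots. For such an action, $m_\nu$ is fixed by the stabilizer $\sW_\nu$.

\begin{prop}\label{prop:action}
A normalized action exists, and it is unique up to conjugation by $T^\vee$.
\end{prop}
\begin{proof}
Let $\alpha$ be simple, and let $n$ be a lift of $s_\alpha$ with constants $\pm1$. For $\nu,\kappa\in\Lambda^\alpha$ we have $s_\alpha(p_{\nu,\kappa})=\pm p_{\nu,\kappa}$. The sign is $+$ because $\alpha$ does not divide $p_{\nu,\kappa}$. So the constants of $n$ form a character of the direct summand $\Lambda^\alpha$ of $\Lambda$. Correcting by an extension of it, we get a lift $n_\alpha$ with constants $\pm1$ which fixes $r^\nu$ for all $\nu\in\Lambda^\alpha$.

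Suppose that $n$ lifts an involution $\pi$ and fixes $r^{\nu+\pi\nu}$. We claim that
\begin{equation}\label{square}
n^2(r^\nu)=(-1)^{k}r^\nu,\qquad k=\sum_{\xi\in\N,\ \pi\xi=-\xi}\xi(\nu).
\end{equation}
We may work modulo $\hbar$, where $\mc C^T_\hbar$ is commutative and $r^\nu n(r^\nu)=p\,r^{\nu+\pi\nu}$. Up to a constant, $p=\prod_{\xi\in\N}\xi^{d_\xi}$ with $2d_\xi=|\xi(\nu)|+|\xi(\pi\nu)|-|\xi(\nu+\pi\nu)|$. Applying $n$ gives $n^2(r^\nu)=(\pi(p)/p)r^\nu$. Since $d_\xi=d_{-\xi}=d_{\pi\xi}$, only the $\xi$ with $\pi\xi=-\xi$ contribute to $\pi(p)/p$. This proves \eqref{square}. By Lemma \ref{lem:parity} we get $n_\alpha^2=1$.

For the braid relations we adapt the argument of Tits \cite{Tit66}. Let $\alpha\ne\beta$ be simple, and let $t\in T^\vee$ be the ratio of the two sides of their braid relation. It takes values $\pm1$. The relation has the form $nn_\alpha=n_{\alpha'}n$, where $n$ lifts an element taking $\alpha$ to $\alpha'\in\{\alpha,\beta\}$. Both sides send $r^\nu$ to $n(r^\nu)$ when $\nu\in\Lambda^\alpha$. By symmetry, $t$ is trivial on $\Lambda^\alpha+\Lambda^\beta$.

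The image of $(\alpha,\beta):\Lambda\to\bZ^2$ contains the images of $\alpha^\vee$ and $\beta^\vee$. Inspecting the four root systems of rank two, we see that $\Lambda^\alpha+\Lambda^\beta$ has index $1$ or $3$ in $\Lambda$, so that $t=1$, with one exception. The exception occurs when $\alpha\perp\beta$ and the image is $\{(k,l)\mid k\equiv l \bmod 2\}$. Then the weight spaces with weights in $\bQ\alpha+\bQ\beta$ span a symplectic representation of $SO_4$, so all have even dimension. Now \eqref{square} gives $(n_\alpha n_\beta)^2=1$, as required.

In two normalized actions, the lifts of a simple reflection $s_\alpha$ differ by a character $\nu\mapsto c_\alpha^{\alpha(\nu)}$. Conjugation by $t\in T^\vee$ changes the lift by $\nu\mapsto t(\alpha^\vee)^{\alpha(\nu)}$. The simple coroots are linearly independent, so uniqueness follows.
\end{proof}

\subsection{Walls and signs}\label{ssec:walls}
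Fix a normalized action. Let $\widehat\sW=\Lambda\rtimes\sW$, with translations $t_\nu$, and set
\[
\mc B=\mc D\rtimes\sW=\bigoplus_{g\in\widehat\sW}\mc B_g,\qquad \mc B_{t_\nu\pi}=Fr^\nu\pi .
\]
Elements of the $\mc B_g$ are called \emph{monomials}.

A \emph{root wall} is a divisor $\alpha=k\hbar$ in $\Spec R$. A \emph{matter wall} is a divisor $\xi=(k+\hf)\hbar$ with $\xi\in\N$. Here $k\in\bZ$. For a wall $H$, let $\ell_H$ be a linear equation of $H$, and let $d_H$ be the number of pairs $(\xi,k)$ which define it as a matter wall. The function $d_H$ is $\widehat\sW$-invariant. Setting $\hbar=1$ and fixing a small generic real point of $\ft_F$, we also view the walls as distinct hyperplanes in $\ft_{\mathbb R}$. No point of $\Lambda$ lies on a matter wall.

A root wall with $d_H=0$ is called a \emph{mirror}, and a root wall with $d_H>0$ is called \emph{blocked}. The root wall $\alpha=k\hbar$ has $d_H=0$ for even $k$ and $d_H=d_\alpha$ for odd $k$. So $d_H\ge2$ on blocked walls, by Lemma \ref{lem:parity}. Put $d'_H=d_H-2$ on blocked walls and $d'_H=d_H$ otherwise. For $\eta,\eta'\in\ft_{\mathbb R}$ off the matter walls, define
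\[
\Theta(\eta,\eta')=\hf\sum_{H\text{ separates }\eta,\eta'}d'_H[H],\qquad
\dv(fr^\nu\pi)=\dv f+\hf\sum_{H\text{ separates }0,\nu}d_H[H].
\]
The description of $p_{\nu,\kappa}$ shows that $\dv(bb')=\dv b+g\dv b'$ for monomials $b\in\mc B_g$ and $b'$. Set
\[
\mc B_g(\eta,\eta')=\{b\in\mc B_g\mid \dv b\ge\Theta(\eta,g\eta')+\Theta(0,\eta)-g\Theta(0,\eta')\}.
\]
Both sides of this inequality are congruent to $\Theta(0,g0)$ modulo integral divisors. Hence $\mc B_g(\eta,\eta')$ is a free $R$-module of rank one, and equality holds for its generators. Since $d'_H\ge0$, we have
\begin{equation}\label{compose}
\mc B_g(\eta,\eta')\,\mc B_h(\eta',\eta'')\subset\mc B_{gh}(\eta,\eta''),
\end{equation}
with equality if the path $\eta\to g\eta'\to gh\eta''$ crosses no matter wall twice. The module $\mc B_{t_\nu}(0,0)$ is generated by $(\prod\ell_H^{-1})r^\nu$, the product being over the blocked walls separating $0$ and $\nu$.

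Let $H$ be a mirror, with reflection $s_H\in\widehat\sW$ and local ring $R_H$. Write $\ord_Hb\in\bZ$ for the coefficient of $[H]$ in $\dv b$. A \emph{sign} on $H$ is an element $\sigma\in\mc B_{s_H}$ with $\sigma^2\in1+\ell_HR_H$, taken up to multiplication by $1+\ell_HR_H$. Since $s_H$ fixes $H$ pointwise, any two signs on $H$ are equal or opposite.

Let $p\in H$ be a real point off the matter walls. By \eqref{compose}, the square of a generator of $\mc B_{s_H}(p,p)$ is a nonzero constant. So $H$ has exactly two signs, each represented by an involution in $\mc B_{s_H}(p,p)$.

If $b\in\mc B_g$ and $\ord_{gH}b=0$, then $\sigma\mapsto b\sigma b^{-1}$ takes signs on $H$ to signs on $gH$. This does not depend on $b$, so $\widehat\sW$ acts on the set of mirrors with a sign.

\begin{lem}\label{lem:signs}
There is a $\widehat\sW$-invariant choice of signs $\sigma_H$ such that $\sigma_H=s_\alpha\in\sW$ for $H=\ker\alpha$.
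\end{lem}
\begin{proof}
We must show that the stabilizer of a mirror fixes its signs. The stabilizer of $\ker\alpha$ consists of the $t_\nu\pi$ with $\nu\in\Lambda^\alpha$ and $\pi\alpha=\pm\alpha$. For these, $r^\nu\pi$ commutes with $s_\alpha$.

Every mirror not conjugate to some $\ker\alpha$ is conjugate to $H=\{\alpha=\hbar\}$, where $\alpha(\Lambda)=2\bZ$ and $d_\alpha=0$. Its stabilizer is generated by $s_H$, the $t_\nu$ with $\nu\in\Lambda^\alpha$, and the $s_\beta$ with $\beta\perp\alpha$. Write a sign as $\sigma=q^{-1}r^{\alpha^\vee}s_\alpha$ with $q\in F$. On $H$, the function $q^2$ is a constant multiple of $p_{\alpha^\vee,-\alpha^\vee}$. The element $s_H$ acts through conjugation by $\sigma$, so it fixes $\sigma$.

Conjugation by $r^\nu$ multiplies $\sigma$ by $(q/t_\nu q)(p_{\nu,\alpha^\vee}/p_{\alpha^\vee,\nu})$. The last two polynomials have equally many factors for each $\xi$, and only those $\xi$ with $\xi(\nu)\ne0$ occur. So the multiplier tends to $1$ along a generic line in $H$ of direction $\nu$. As it equals $\pm1$ on $H$, it equals $1$.

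The element $s_\beta$ commutes with $r^{\alpha^\vee}s_\alpha$. So it multiplies the sign by $(-1)^k$, where $k$ is the order of $q|_H$ along $\beta=0$. Counting factors of $p_{\alpha^\vee,-\alpha^\vee}$ gives
\[
2k=\#\{\xi\in\N\cap(\bQ\alpha+\bQ\beta)\mid\xi(\alpha^\vee)\text{ is odd}\}.
\]
Neither of $\alpha\pm\beta$ is a root, since $\alpha$ would take the value $1$ on its coroot. So the weight spaces with weights in $\bQ\alpha+\bQ\beta$ span a symplectic representation of $SL_2\times SL_2$. Its constituents $V\boxtimes V'$ with $\dim V$ even have total dimension $4k$. In each of them $\dim V'$ is even too, because $d_\alpha=0$. They are therefore orthogonal and have even multiplicity. Hence $8$ divides $4k$.
\end{proof}

\subsection{The monopole basis}
Fix signs as in Lemma \ref{lem:signs}. For a mirror $H$, let $\mc L_H\subset\mc B$ be the span of the monomials with $\ord_H\ge0$, and set
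\[
\mc O_H=R_H+R_H\,\ell_H^{-1}(1-\sigma_H).
\]
This does not depend on the representative $\sigma_H$. Taking an involutive one shows that $\mc O_H$ is a ring, namely a nil-Hecke algebra of rank one.

\begin{dfn}\label{def:C}
Let $\mc H(\eta,\eta')$ be the set of $x=\sum_gx_g\in\mc B$ such that
\begin{enumerate}
\item each $x_g$ lies in $\mc B_g(\eta,\eta')$ after inverting the equations of all mirrors;
\item $x\in\mc O_H\mc L_H$ for every mirror $H$.
\end{enumerate}
Let $\e=|\sW|^{-1}\sum_{\pi\in\sW}\pi$. The \emph{quantized Coulomb branch} is
\[
\mc C_\hbar=\mc C_\hbar(G,\M)=\{x\in\mc D^\sW\mid x\e\in\mc H(0,0)\}.
\]
\end{dfn}

\begin{lem}\label{lem:ring}
We have $\mc H(\eta,\eta')\mc H(\eta',\eta'')\subset\mc H(\eta,\eta'')$. In particular $\mc C_\hbar$ is an algebra containing $(\mc C^T_\hbar)^\sW$.
\end{lem}
\begin{proof}
Condition (1) follows from \eqref{compose}. The $R_H$-module $\mc L_H$ is spanned by monomials $b\in\mc B_g$ with $\ord_Hb=0$. For such $b$ and $H'=g^{-1}H$, we have $b\mc O_{H'}b^{-1}=\mc O_H$ and $b\mc L_{H'}=\mc L_H$. This gives (2).
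\end{proof}

Up to isomorphism, $\mc C_\hbar$ does not depend on our choices. Indeed, the only freedom in Lemma \ref{lem:signs} is one sign for each simple root $\alpha$ with $\alpha(\Lambda)=2\bZ$. It is reversed by an element
\begin{equation}\label{flip}
t\in T^\vee,\qquad t(\alpha^\vee)=-1,\qquad t(\beta^\vee)=1\ \text{ for all other simple }\beta,
\end{equation}
and such $t$ commutes with the action of $\sW$.

Write $\kappa\prec\nu$ if $\kappa$ lies in the convex hull of $\sW\nu$ but not in $\sW\nu$. The \emph{support} of $\sum f_\kappa\sD^\kappa$ is $\{\kappa\mid f_\kappa\ne0\}$.

\begin{thm}[Monopole basis]\label{thm:basis}
For $\nu\in\Lambda$ and $f\in R^{\sW_\nu}$, the algebra $\mc C_\hbar$ contains an element
\begin{equation}\label{monopole}
M_{\nu,f}=\sum_{\pi\in\sW/\sW_\nu}\pi(fm_\nu)+(\text{terms supported on }\kappa\prec\nu).
\end{equation}
These elements form a basis of $\mc C_\hbar$ as a left $R^\sW$-module when $\nu$ runs over dominant cocharacters and $f$ runs over an $R^\sW$-basis of $R^{\sW_\nu}$.
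\end{thm}
\begin{proof}
\emph{Existence.} Consider the segment $\eta+t\nu$, $\varepsilon\le t\le1-\varepsilon$, where $\eta$ is generic and $|\eta|\ll\varepsilon\ll1$. It crosses the walls strictly separating $0$ and $\nu$, one at a time, and no others. Let $H_1,\dots,H_l$ be the mirrors among them, crossed in this order at points $p_1,\dots,p_l$. Put $p_0=0$. Represent $\sigma_{H_k}$ by an involution in $\mc B_{s_{H_k}}(p_k,p_k)$. Then $\partial_k=\ell_{H_k}^{-1}(1-\sigma_{H_k})$ lies in $\mc H(p_k,p_k)$. Choose generators $b_k$ of $\mc B_1(p_k,p_{k+1})$ for $k<l$, and $b_l$ of $\mc B_{t_\nu}(p_l,0)$. Then
\[
X=b_0\partial_1b_1\cdots\partial_lb_l\in\mc H(0,0).
\]

Expand this product. By the equality case of \eqref{compose}, the term with no $\sigma$ is a nonzero constant times $\delta_\nu m_\nu$, where $\delta_\nu=\prod_{\alpha(\nu)>0}\alpha$. Every other term lies in some $\mc B_{gt_\nu}$ with $g=s_{H_{k_1}}\cdots s_{H_{k_n}}$, $k_1<\dots<k_n$ and $n\ge1$. We claim that $g\nu\prec\nu$. Fold the segment successively at $p_{k_n},\dots,p_{k_1}$. The folded path goes from near $0$ to near $g\nu$ with velocities in $\sW\nu$. In the limit we see that $g\nu$ lies in the convex hull of $\sW\nu$. The folded path meets root walls at the same times as the segment, but does not cross them at the folds. So fewer root walls strictly separate $0$ from $g\nu$ than from $\nu$, and $g\nu\notin\sW\nu$.

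Let $\delta=\prod_{\alpha>0}\alpha$ and let $\e_-$ be the antisymmetrizer. Then $\e\delta^{-1}=\delta^{-1}\e_-$ lies in $\mc H(0,0)$, since $\e_-=\hf(1-s_\alpha)\e_-$ for all $\alpha$. Hence $\e\delta_\nu^{-1}fX\e\in\mc H(0,0)$. Up to a nonzero constant, this element is $M_{\nu,f}\e$ with $M_{\nu,f}$ of the form \eqref{monopole}.

\emph{Spanning.} Let $x=\sum x_\kappa\in\mc C_\hbar$, with $x_\kappa\in F\sD^\kappa$. Let $\nu$ be maximal in its support, and write $x_\nu=fm_\nu$. It suffices to show $f\in R$, since we can then subtract $M_{\nu,f}$ and continue. By (1), $f$ has poles only along mirrors. Let $H=\{\alpha=k\hbar\}$ be a mirror. By (2), $x_\nu$ has at most a simple pole along $H$. So we may assume $\ell_H\nmid\eu_\nu$, and we must show $\ord_Hx_\nu\ge0$. Condition (2) implies $(1+\sigma_H)\ell_Hx\e\in\ell_H\mc L_H$, and thus
\begin{equation}\label{residue}
\ell_Hx_\nu\e+\sigma_H\ell_Hx_{s_H\nu}\e\in\ell_H\mc L_H .
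\end{equation}

If $\nu\in H$, then $\sigma_H=r^\nu s_\alpha(r^\nu)^{-1}$. The two terms of \eqref{residue} are then congruent, and we are done. Otherwise choose the sign of $\alpha$ so that $\alpha(\nu)>k$. Then $k<0$, as $\ell_H\nmid\eu_\nu$. So $\nu$ lies strictly between $s_H\nu$ and $s_\alpha s_H\nu$. Hence $\nu\prec s_H\nu$ and $x_{s_H\nu}=0$, and we are done again.

Linear independence is clear from \eqref{monopole}.
\end{proof}

Give linear forms and $\hbar$ degree $1$, and put $\deg r^\nu=\hf\sum_{\xi\in\N}|\xi(\nu)|$. Then $\mc C_\hbar$ is graded, and we may take $M_{\nu,f}$ homogeneous when $f$ is.

The coefficients of elements of $\mc C_\hbar$ have poles only along root walls. So $\hbar$ and the coordinates on $\ft_F$ can be specialized. By \eqref{monopole}, each specialization of $\mc C_\hbar$ embeds in the corresponding ring of difference operators and retains the monopole basis.

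\section{The classical limit}\label{sec:classical}

In this section, we characterize the classical limit of $\mc C_\hbar$ by two properties, identify it with $\bC[\mc M_C(G,\M)]$, and study its singularities.

\subsection{A uniqueness theorem}
Let $R_0=\bC[\ft]$, $\mc C_0^T$ and $\mc C_0$ be obtained from $R$, $\mc C^T_\hbar$ and $\mc C_\hbar$ by setting $\hbar$ and the coordinates on $\ft_F$ to zero. They are Poisson subalgebras of the commutative ring $\mc D_0=\bC(\ft)[\Lambda]$, with bracket induced by $\hbar^{-1}[\,,]$. The uniqueness in Proposition \ref{prop:action} also holds for $\mc D_0$, with the same proof.

Put $\Gamma=R_0^\sW$. For a root $\alpha$, let $S_\alpha$ be the ring of $s_\alpha$-invariants in the local ring $(R_0)_{(\alpha)}$. It is a discrete valuation ring with uniformizer $\alpha^2$, and it is a localization of an \'etale $\Gamma$-algebra.

\begin{dfn}
A \emph{Coulomb algebra} for $(G,\M)$ is a subalgebra $A\subset\mc C_0^T[\delta^{-1}]^\sW$, for some normalized action, such that
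\begin{enumerate}
\item[(C1)] $A$ has a $\Gamma$-basis of elements of the form \eqref{monopole}, where $\nu$ is dominant and $f$ runs over a $\Gamma$-basis of $R_0^{\sW_\nu}$;
\item[(C2)] for each root $\alpha$, the subring $A_\alpha=S_\alpha A$ of $\mc D_0$ is graded by $\Lambda/(\Lambda\cap\bQ\alpha^\vee)$.
\end{enumerate}
\end{dfn}

By (C1), we have $A_\alpha=S_\alpha\otimes_\Gamma A$ and
\begin{equation}\label{intersect}
A[\delta^{-2}]=\mc C_0^T[\delta^{-1}]^\sW,\qquad A=A[\delta^{-2}]\cap\bigcap_\alpha A_\alpha .
\end{equation}

The algebra $\mc C_0$ is a Coulomb algebra. Indeed, (C1) is Theorem \ref{thm:basis}. For (C2), let $y$ be an $s_\alpha$-invariant linear form. Then $dy$ is an $S_\alpha$-linear combination of differentials of elements of $\Gamma$. So $S_\alpha\mc C_0$ is stable under $\{y,\cdot\}$, which multiplies $\sD^\nu$ by $y(\nu)$.

Fix a root $\alpha$ and let $\alpha(\Lambda)=k\bZ$. Choose $\omega\in\Lambda$ with $\alpha(\omega)=k$, taking $\omega=\alpha^\vee$ if $k=2$. Put $r_+=r^\omega$ and $r_-=s_\alpha(r_+)$. If $\nu\in\Lambda^\alpha$, then $p_{\nu,\kappa}$ is a unit in $(R_0)_{(\alpha)}$ for all $\kappa$. So $S'=\bigoplus_{\nu\in\Lambda^\alpha}S_\alpha r^\nu$ is a Laurent polynomial ring over $S_\alpha$. It contains $r_+r_-$.

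\begin{lem}\label{lem:local}
Let $A$ be a Coulomb algebra. Then $A_\alpha$ has the $S'$-basis $\{X^n,X^nY\mid n\ge0\}$, where
\[
X=\alpha^{-k}\big(r_++(-1)^kr_-\big)+\alpha^{-2}c,\qquad Y=\alpha^{1-k}\big(r_+-(-1)^kr_-\big).
\]
Here $c=0$ if $k=1$, while $c\in S'$ and $c^2\equiv4r_+r_-\bmod\alpha^2$ if $k=2$. Moreover, for some $c'\in S'$,
\begin{equation}\label{hypersurface}
Y^2=\alpha^2X^2-2cX+c' .
\end{equation}
\end{lem}
\begin{proof}
By \'etaleness the ring $S_\alpha\otimes_\Gamma R_0^{\sW_\nu}$ is normal. So it is a product of copies of $S_\alpha$ and $(R_0)_{(\alpha)}$, indexed by the $s_\alpha$-orbits in $\sW\nu$ of size one and two. Also $\eu_\kappa$ is $\alpha^{|\alpha(\kappa)|}$ times a unit. By (C1), $A_\alpha$ therefore has an $S_\alpha$-basis whose leading parts are
\[
r^\kappa\quad(\alpha(\kappa)=0),\qquad (1+s_\alpha)\big(\alpha^{j-\alpha(\kappa)}r^\kappa\big)\quad(\alpha(\kappa)>0,\ j=0,1).
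\]
By (C2) we may discard the lower terms which lie off the line $\kappa+\bQ\alpha^\vee$. The remaining lower terms $\kappa'$ satisfy $|\alpha(\kappa')|<\alpha(\kappa)$.

Hence $S'\subset A_\alpha$. The two basis elements for $\kappa=\omega$ are $X=X_0+b$ and $Y=Y_0+b'$, where $X_0,Y_0$ are the leading parts and $b,b'\in S'[\alpha^{-2}]$. Comparing leading parts shows that the $X^n$ and $X^nY$ form an $S'$-basis. We compute
\[
\alpha^2X^2-Y^2=2\alpha^2bX-2b'Y+\big(b'^2-\alpha^2b^2+4(-1)^k\alpha^{2-2k}r_+r_-\big).
\]
All three coefficients on the right must lie in $S'$. Thus $b'\in S'$, and we may take $b'=0$. Further, $c=\alpha^2b$ lies in $S'$ and $c^2\equiv4(-1)^k\alpha^{4-2k}r_+r_-\bmod\alpha^2$. If $k=1$, this forces $b\in S'$, and we may take $b=0$.
\end{proof}

\begin{thm}\label{thm:unique}
Any two Coulomb algebras for $(G,\M)$ are conjugate under $T^\vee$.
\end{thm}
\begin{proof}
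We may assume that they have the same action of $\sW$. By Lemma \ref{lem:local}, $A_\alpha$ is then determined if $k=1$. If $k=2$, it is determined by $c\bmod\alpha^2$, which is unique up to sign. For simple $\alpha$, the element \eqref{flip} reverses this sign and preserves $A_\beta$ for the other simple roots $\beta$. So we may assume that the rings $A_\alpha$ agree for all simple roots, and hence for all roots. Now apply \eqref{intersect}.
\end{proof}

\subsection{Comparison with the Coulomb branch}
We use the following features of the construction in \cite{BDFRT}. There is a commutative ring object $\mathscr A_{G,\M}$ in the equivariant derived category of the affine Grassmannian $\mathrm{Gr}_G$, and $\bC[\mc M_C(G,\M)]=H^*_G(\mathrm{Gr}_G,\mathscr A_{G,\M})$. The object is obtained by $!$-pullback from $\mathrm{Gr}_{Sp(\M)}$, so its $!$-restriction to $\mathrm{Gr}_T$ is the ring object $\mathscr A_{T,\M}$. In cotangent type the construction recovers that of \cite{BFN18,BFN19b}. In particular $H^*_T(\mathrm{Gr}_T,\mathscr A_{T,\M})=\mc C_0^T$, with the point $\nu$ contributing $R_0r^\nu$.

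\begin{thm}\label{thm:BDFRT}
There is an isomorphism of $\Gamma$-algebras $\bC[\mc M_C(G,\M)]\cong\mc C_0$.
\end{thm}
\begin{proof}
Write $\mathscr A=\mathscr A_{G,\M}$ and $A=H_G^*(\mathrm{Gr}_G,\mathscr A)$. We check that $A$ is a Coulomb algebra, following \cite[\S\S5--6]{BFN18}. The ring structure on $\mathscr A_{T,\M}$ is induced from that on $\mathscr A$. So pushforward is a $\sW$-equivariant homomorphism of $R_0$-algebras
\[
\mc C_0^T\longrightarrow H_T^*(\mathrm{Gr}_G,\mathscr A)=R_0\otimes_\Gamma A .
\]
Here $\sW$ permutes the summands $R_0r^\nu$, so it acts by lifts. By the localization theorem the map becomes an isomorphism after inverting $\delta$.

The orbit $\mathrm{Gr}^\nu$ is smooth and simply connected, and the costalk of $\mathscr A$ at $\nu$ has dimension one. So the $!$-restriction of $\mathscr A$ to $\mathrm{Gr}^\nu$ is a shifted constant sheaf. Its equivariant cohomology is free of rank one over $R_0^{\sW_\nu}$. The tangent space at $\nu$ has Euler class $\pm\eu_\nu|_{\hbar=0}$. By the fixed point formula, a generator localizes to a $\sW$-invariant element whose $\nu$-component is a nonzero constant times $m_\nu$. In particular the action is normalized.

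The connecting maps for the filtration by orbit closures are maps between free $\Gamma$-modules which vanish after localization. So they vanish, $A$ embeds in $\mc C_0^T[\delta^{-1}]^\sW$, and (C1) holds.

Let $L\subset G$ be the centralizer of $\ker\alpha\subset\ft$. By localization, $(R_0)_{(\alpha)}\otimes_\Gamma A$ is the localized cohomology of the $!$-restriction of $\mathscr A$ to $\mathrm{Gr}_L$. It is therefore graded by $\pi_0(\mathrm{Gr}_L)=\Lambda/\bZ\alpha^\vee$. Taking $s_\alpha$-invariants gives (C2). Now apply Theorem \ref{thm:unique}.
\end{proof}

\subsection{Symplectic singularities}
We give $\mc M_C(G,\M)$ the Poisson structure of $\mc C_0$.

\begin{thm}\label{thm:symp}
The scheme $\mc M_C(G,\M)$ is a normal irreducible affine variety with symplectic singularities.
\end{thm}
\begin{proof}
The ring $A=\mc C_0$ is a domain, since it lies in $\mc D_0$.

\emph{Finite generation.} The hyperplanes $\xi=0$ cut the dominant chamber into finitely many closed rational cones. On each of them $m_\nu m_\kappa=m_{\nu+\kappa}$. Let $\nu_1,\dots,\nu_l$ generate the monoid of lattice points of such a cone. For $\nu=\sum n_j\nu_j$, put $\nu^\circ=\sum_{n_j>0}\nu_j$. Then $\sW_\nu=\sW_{\nu^\circ}$, and $M_{\nu^\circ,f}\prod_{n_j>0}M_{\nu_j,1}^{\,n_j-1}$ has the form \eqref{monopole}. There are finitely many $\nu^\circ$, so $A$ is finitely generated.

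\emph{Normality.} The variety $\Spec\mc C_0^T$ has symplectic singularities by \cite{Bel23}. Hence so does its quotient $\mc Z$ by $\sW$ \cite[Proposition 2.4]{Bea00}. By \eqref{intersect}, the morphism $\Spec A\to\mc Z$ is an isomorphism over $\delta\ne0$. Consider the hypersurface \eqref{hypersurface}. At a singular point with $\alpha^2=0$ we have $Y=0$, and the derivative with respect to $\alpha^2$ gives a monic quadratic equation for $X$. These points have codimension at least two. So $A_\alpha$ is normal, and $A$ is normal by \eqref{intersect}.

\emph{The symplectic form.} Let $y_j$ be a basis of the $s_\alpha$-invariant linear forms, and let $\kappa_j$ be a basis of $\Lambda^\alpha$. The top power of the generically defined symplectic form is a constant times
\[
\bigwedge_j(dy_j\wedge d\log r^{\kappa_j})\wedge d\alpha\wedge d\log r_+
=\bigwedge_j(dy_j\wedge d\log r^{\kappa_j})\wedge\frac{d(\alpha^2)\wedge dX}{2Y}.
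\]
The equality holds because $dX\equiv\alpha^{-1}Y\,d\log r_+$ modulo the other differentials. The right side is the residue form of \eqref{hypersurface}, so it has no zeros or poles in codimension one. As $A$ is free over $\Gamma$, every prime divisor of $\Spec A$ inside $\delta^2=0$ is accounted for by some $A_\alpha$. So the Poisson structure is nondegenerate in codimension one, and hence on the smooth locus.

Finally, a resolution of $\Spec A$ maps birationally to $\mc Z$. Outside codimension two this map lifts to a resolution of $\mc Z$, on which the symplectic form is regular. So the form is regular on the resolution of $\Spec A$.
\end{proof}

\section{Gauge theories of quasi-split ADE types}\label{sec:quivers}

In this section, we recall the iGKLO homomorphism, attach a gauge theory to it, and state the identification theorems.

\subsection{The iGKLO homomorphism}\label{ssec:iGKLO}
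We use the notation of \cite[\S3]{LWW1}. Thus $\I=\I_1\sqcup\I_0\sqcup\I_{-1}$ is an ADE diagram with involution $\tau$ and Cartan matrix $(c_{ij})$. Here $\I_0$ is the set of fixed nodes, $\I_1$ is connected, and $\I_{-1}=\tau\I_1$. We write $i\leftrightarrow j$ for adjacent nodes. Let $\la$ be dominant and $\tau$-invariant, and let $\mu\le\la$ be even spherical. Write $\la-\mu=\sum\bv_i\alpha_i^\vee$ and $\bw_i=\langle\la,\alpha_i\rangle$.

For $i\in\I_0$, let $\theta_i,\varsigma_i\in\{0,1\}$ be the parities of $\bv_i,\bw_i$, and let $\vartheta_i=\max\{\theta_j\mid c_{ij}\ne0\}$. All three are zero for $i\notin\I_0$. It is assumed that $\theta_i\theta_j=0$ when $i\leftrightarrow j$. The number $\wp_i$ is $\pm1$ if $i\leftrightarrow\tau i$, according to a fixed orientation, and is $0$ otherwise.

There are independent variables $w_{i,r}$ and $z_{i,s}$, for $i\in\I_0\sqcup\I_1$, and monic polynomials $\W_i(u)$, $\Z_i(u)$ of degrees $\bv_i$, $\bw_i$. The nonzero roots of $\W_i$ are the $w_{i,r}$ for $i\in\I_1$, the $\pm w_{i,r}$ for $i\in\I_0$, and the $-w_{\tau i,r}$ for $i\in\I_{-1}$. The same holds for $\Z_i$ and the $z_{i,s}$.

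We index the nonzero roots of $\W_i$ as $w_a$, $a\in\J_i$. The set $\J=\bigsqcup\J_i$ has an involution $a\mapsto-a$ with $w_{-a}=-w_a$. Let $\eth_a$ be the shift $w_a\mapsto w_a+1$, so that $\eth_{-a}=\eth_a^{-1}$. Set
\[
\mathfrak S=\prod_{i\in\I}\mathrm{Sym}(\J_i),\qquad \sW'=\{\pi\in\mathfrak S\mid\pi(-a)=-\pi(a)\},\qquad P_i=\Z_i\prod_{j\leftrightarrow i}\W_j .
\]
The degree of $P_i$ is even, since $\mu$ is even.

By \cite[Theorem 3.6 and \S3.4]{LWW1}, the TSTY $\Yt^\la_\mu$ is generated by its Gelfand--Tsetlin subalgebra $\bC[\bm z][w]^{\sW'}$ and the operators
\begin{equation}\label{Bn}
B_i^{(n+1)}=\sum_{a\in\J_i}(w_a-\hf)^n\chi_a+\delta_{n,0}\,\psi_i,\qquad
\chi_a=\pm\Big(1-\frac1{2w_a}\Big)^{-\vartheta_i}\frac{P_a(w_a-\frac12)}{\W_i'(w_a)}\,\eth_a^{-1},
\end{equation}
for $i\in\I$ and $n\ge0$. We need the following properties, which are read off from the formulas there.\footnote{In the second sum of the formula for $B_i(u)$, $i\in\I_0$, we read the product over $j\to i$, $j\in\I_{\pm1}$, with $\W_{\tau j}$ in place of $\W_j$. This is forced by the relation between $B_i$ and $H_i$.}
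\begin{enumerate}
\item[(G1)] The $P_a$ are monic and $P_a(u)P_{-a}(-u)=\pm P_i(u)$. Consider the forms $\xi=w_a-y$, where $a\in\J_i$ and $y$ is a nonzero root of $P_i$. One form is selected from each pair $\pm\xi$, and $u-y$ divides $P_a$ exactly when $w_a-y$ is selected.
\item[(G2)] The functions $\chi_a\chi_{-a}$ satisfy $\pi(\chi_a\chi_{-a})=\chi_{\pi a}\chi_{-\pi a}$ for $\pi\in\sW'$. (The signs agree because $\deg P_i$ is even.)
\item[(G3)] If $\theta_i=0$ then $\psi_i=0$. If $\theta_i=1$, then $\psi_i\prod_r(\frac14-w_{i,r}^2)$ is a square root of $P_i(0)$. It is a constant times the product of all $z_{i,s}$ and all $w_{j,r}$ with $j\leftrightarrow i$, $j\in\I_0\sqcup\I_1$.
\end{enumerate}

Replace $\hf$ by $\hbar/2$ throughout, and let $\eth_a$ shift by $\hbar$. We use the same symbols for these homogeneous operators. Let $b_i^{(n)}$, $x_a$ and $\bar\psi_i$ be the values of $B_i^{(n)}$, $\chi_a$ and $\psi_i$ at $\hbar=0$, $\bm z=0$. Let $\mc P$ be the Poisson algebra generated by $\Gamma'=\bC[w]^{\sW'}$ and the $b_i^{(n)}$. By \cite[\S\S1.3--1.4]{LWW2}, $\mc P$ is the image of the classical iGKLO homomorphism, and
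\begin{equation}\label{P}
\mc P=\bC[\overline C{}^\la_\mu].
\end{equation}
The variety $\overline C{}^\la_\mu$ is the whole islice when the latter is irreducible.

\subsection{The gauge theory}\label{ssec:gauge}
Consider a partition $\I_0=\I^+\sqcup\I^-$ in which adjacent nodes lie in different parts, and all nodes with $\theta_i=1$ lie in $\I^-$. Put $o_i=1-\vartheta_i$ for $i\in\I^+$, and $o_i=0$ for all other $i\in\I$. Set $k_i=\sum_{j\leftrightarrow i}\theta_j$, $l_i=\sum_{j\leftrightarrow i}o_j$, and
\begin{equation}\label{ni}
n_i=\begin{cases}
k_i+\varsigma_i-2\vartheta_i,& i\in\I^+,\\
2-2\theta_i-l_i,& i\in\I^-,\\
k_i-l_i,& i\in\I_1.
\end{cases}
\end{equation}
The partition is \emph{admissible} if all $n_i\ge0$. For $i\in\I_0$, the number $k_i+\varsigma_i$ is even. Hence $n_i$ is even and nonnegative on $\I^+$, and $k_i=\varsigma_i=0$ on $\I^-$.

Fix an admissible partition, and choose vector spaces as follows.
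\[
\begin{array}{c|c|c}
& V_i& E_i\\ \hline
i\in\I^+&\text{orthogonal, dimension }\bv_i+o_i&\text{symplectic, dimension }\bw_i-\varsigma_i+n_i\\
i\in\I^-&\text{symplectic, dimension }\bv_i-\theta_i&\text{orthogonal, dimension }\bw_i+n_i\\
i\in\I_1&\text{dimension }\bv_i&\text{dimension }\bw_i+n_i+|\wp_i|
\end{array}
\]
Define $G=\prod_{\I^+}SO(V_i)\times\prod_{\I^-}Sp(V_i)\times\prod_{\I_1}GL(V_i)$ and
\begin{gather*}
\M=\bigoplus_{\{i,j\}\subset\I_0}V_i\otimes V_j\ \oplus\ \bigoplus_{i\in\I_0}V_i\otimes E_i\ \oplus\ \mathbf U\oplus\mathbf U^*,\\
\mathbf U=\bigoplus_{\{i,j\}\not\subset\I_0}\operatorname{Hom}(V_i,V_j)\ \oplus\ \bigoplus_{i\in\I_1}\operatorname{Hom}(E_i,V_i)\ \oplus\bigoplus_{i\in\I_1,\ \wp_i\ne0}\textstyle\bigwedge^2V_i .
\end{gather*}
Here $\{i,j\}$ runs over the edges of $\I_0\sqcup\I_1$. The nonzero weights of $V_i$ are the $w_a$, $a\in\J_i$. Let $T_F$ act on $E_i$ with weights the nonzero roots of $\Z_i$, together with $n_i$ zeros. If $\wp_i\ne0$ there is one further independent weight. We specialize it to $-\wp_i\hbar/4$ after forming $\mc C_\hbar$, and keep the notation $\mc C_\hbar$.

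The representation $\M$ is anomaly-free. Indeed, $\sum_{\xi\in\N}\xi$ is $\sW$-invariant modulo $2$, so \eqref{anomaly} holds when $\alpha(\Lambda)=\bZ$. For a long root of $Sp(V_i)$, the sum in \eqref{anomaly} is congruent to $l_i+n_i$, which is even.

Let $\mathsf O$ be the set of $j\in\I^+$ for which $V_j$ has positive even dimension. Then $\sW'/\sW=\{\pm1\}^{\mathsf O}$. Define
\begin{equation}\label{Sigma}
\Sigma=\Big\{(\varepsilon_j)\in\{\pm1\}^{\mathsf O}\ \Big|\ \prod_{j\in\mathsf O,\ j\leftrightarrow i}\varepsilon_j=1\text{ whenever }\theta_i=1\text{ and }\bw_i=0\Big\}.
\end{equation}

\subsection{The identification theorems}

\begin{thm}\label{thm:islice}
For every admissible partition, the following hold.
\begin{enumerate}
\item The group $\Sigma$ acts on $\mc M_C(G,\M)$ by Poisson automorphisms. The quotient is isomorphic, as a Poisson variety, to the normalization of $\overline C{}^\la_\mu$.
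\item The TSTY $\Yt^\la_\mu$ embeds in $\mc C_{\hbar=1}(G,\M)$, which is a finitely generated left module over it.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:TSTY}
Suppose further that $\mathsf O=\varnothing$. Then $\overline C{}^\la_\mu\cong\mc M_C(G,\M)$ and $\Yt^\la_\mu\cong\mc C_{\hbar=1}(G,\M)$. Moreover, $\Yt^\la_\mu$ is a free left module over its Gelfand--Tsetlin subalgebra, and this subalgebra is maximal commutative.
\end{thm}

Both theorems are proved in Section \ref{sec:proofs}.

\begin{rem}\label{rem:examples}
(1) If all $\theta_i=0$, there is an admissible partition, and $\mathsf O=\varnothing$. For $\tau=\mathrm{id}$, put the trivalent node, if any, in $\I^+$. For $\tau\ne\mathrm{id}$, put the fixed node adjacent to $\I_1$, if any, in $\I^-$. In type AIII the choice $\I^+=\varnothing$ works for all $\la,\mu$.

(2) In split type $A_{N-1}$ with $\la=N\varpi_1^\vee$ and $\mu=0$, we get $\Sigma=1$ and the quiver $SO_2-Sp_2-SO_4-Sp_4-\cdots$ of \cite{GW09}. In split type $A_4$ with $\bv=(1,2,2,1)$, there is no admissible partition.
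\end{rem}

\section{Proofs of the identification theorems}\label{sec:proofs}

In this section, we show that the iGKLO operators are monopole operators. We then produce the other monopole operators from them, by comparison with an ordinary quiver gauge theory.

\subsection{iGKLO operators as monopole operators}
Let $\epsilon_a\in\Lambda$ be the cocharacter dual to $w_a$, and identify $\eth_a^{-1}=\sD^{\epsilon_a}$.

\begin{prop}\label{prop:embed}
After applying an automorphism of $\mc D$ composed of maps $\gamma_{w_a}^{\pm1}$ and an element of $T^\vee$, the following hold. Each $\chi_a$ is a constant multiple of $m_{\epsilon_a}$, we have $\pi(\chi_a)=\chi_{\pi a}$ for $\pi\in\sW$, and all $B_i^{(n)}$ are homogeneous elements of $\mc C_\hbar$.
\end{prop}
\begin{proof}
\emph{Matching the factors.} The forms $\xi$ in (G1) are weights of $\M$ of multiplicity one, with one exception. If $i\leftrightarrow\tau i$, a form $\xi=w_a-w_{-a}$ gives the factor $2w_a-\hbar/2=2(w_a+\hbar/4-\hbar/2)$, and $w_a+\hbar/4$ is a weight coming from the extra line in $E_i$. Let the polarization $\N$ contain the selected weights. The remaining weights of $\M$ which do not vanish on $\ft$ are equal to some $w_a$. By \eqref{rem}, it remains to compare the powers of $w_a$ and of $w_a-\hbar/2$ in $\chi_a$ and $m_{\epsilon_a}$.

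For $i\in\I_0$, the exponent of $w_a$ in $\chi_a$ is $\vartheta_i-\theta_i-1$. This equals $-o_i$ on $\I^+$ and $-1$ on $\I^-$, as in $m_{\epsilon_a}$. For other $i$ both exponents are zero.

Next, add the exponent of $w_a-\hbar/2$ in $\chi_a$ to that of $w_{-a}-\hbar/2$ in $\chi_{-a}$. The result is $k_i+\varsigma_i-2\vartheta_i$. For $m_{\epsilon_a}$ and $m_{\epsilon_{-a}}$, the corresponding sum is $n_i$ on $\I^+$, $n_i+l_i-2$ on $\I^-$, and $n_i+l_i$ on $\I_1$. The sums agree by \eqref{ni}. The automorphism $\gamma_{w_a}$ moves one such factor from $\chi_{-a}$ to $\chi_a$. So we can arrange $\chi_a\in\bC^\times m_{\epsilon_a}$.

\emph{Equivariance.} As the action is normalized, there are $\chi'_a\in\bC^\times m_{\epsilon_a}$ with $\pi(\chi'_a)=\chi'_{\pi a}$. Write $\chi_a=c_a\chi'_a$. By (G2), $c_ac_{-a}$ is constant on each $\J_i$. Using $T^\vee$, we can make $c_a$ constant on each $\J_i$. Now $\sW$ permutes the $\chi_a$, and it fixes $\psi_i$ by (G3). So $x=B_i^{(n)}$ is $\sW$-invariant.

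\emph{The residue conditions.} If $\theta_i=1$, then $n_i=l_i=0$, so the walls $w_a=\hbar/2$ with $a\in\J_i$ are mirrors. Thus $x\e$ satisfies condition (1) of Definition \ref{def:C}. Along $\ker\alpha$, the element $x$ has at most a simple pole and $x\e=\hf\alpha^{-1}(1-s_\alpha)\alpha x\e$. So (2) holds there.

The only other poles along mirrors occur for $\theta_i=1$ and $n=1$, along $H=\{w_a=\hbar/2\}$. They come from $\chi_a+\psi_i$. Let $s\in\sW$ change the sign of $w_a$, and set $\sigma=-\psi_i^{-1}\chi_as\in\mc B_{s_H}$. Then
\[
(\chi_a+\psi_i)\e=\psi_i(1-\sigma)\e,\qquad \sigma^2=\frac{\chi_a\chi_{-a}}{\psi_i\,s_H(\psi_i)} .
\]
Put $Q(u)=\prod_{b\in\J_i\setminus\{\pm a\}}(u-w_b)$. From \eqref{Bn} we get
\[
\chi_a\chi_{-a}=\frac{P_i(w_a-\hbar/2)}{4w_a(w_a-\hbar)(w_a-\hbar/2)^2\,Q(w_a)Q(w_a-\hbar)} .
\]
After multiplication by $(w_a-\hbar/2)^2$, both $\chi_a\chi_{-a}$ and $\psi_i\,s_H(\psi_i)$ restrict on $H$ to $-P_i(0)/(\hbar Q(\hbar/2))^2$. So $\sigma$ is a sign on $H$, and $\deg\psi_i=\deg\chi_a$.

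If $\sigma=\sigma_H$, then (2) holds at $H$, and at its $\sW$-conjugates by invariance. If $\sigma=-\sigma_H$, apply the element of $T^\vee$ which negates exactly the $\chi_b$ with $b\in\J_i$.
\end{proof}

In particular $\mc P\subset\mc C_0$ and $\Yt^\la_\mu\subset\mc C_{\hbar=1}$.

\subsection{Leading terms}
Write each $\nu\in\Lambda$ uniquely as $\sum\nu_a\epsilon_a$ with $\nu_a\ge0$ and $\nu_a\nu_{-a}=0$. This identifies $\Lambda$ with a subset of $\bN^\J$. For $\nu\in\bN^\J$, put $|\nu|=\sum\nu_a$ and $\|\nu\|^2=\sum\nu_a^2$. We call $\kappa$ \emph{smaller} than $\nu$ if $(|\kappa|,\|\kappa\|)<(|\nu|,\|\nu\|)$ lexicographically. If $\kappa\prec\nu$, then $\kappa$ is smaller than $\nu$.

For $a\in\J_i$ and $b\in\J_j$, write $c_{ab}=c_{ij}$. When $b\ne\pm a$, the form $w_a-w_b$ is a root if $c_{ab}=2$, a weight of multiplicity one if $c_{ab}=-1$, and neither if $c_{ab}=0$. Hence \eqref{rem} gives, for $b\ne\pm a$,
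\begin{equation}\label{brackets}
\{w_a,x_a\}=x_a,\qquad\{w_b,x_a\}=0,\qquad\{x_a,x_b\}=\frac{c_{ab}\,x_ax_b}{w_a-w_b}.
\end{equation}
It also gives, with $x^\nu=\prod x_a^{\nu_a}$,
\begin{equation}\label{rho}
m_\nu\in\bC^\times\rho_\nu x^\nu,\qquad \rho_\nu=\prod_{\{a,b\},\ a\ne b}(w_a-w_b)^{c_{ab}\min(\nu_a,\nu_b)} .
\end{equation}

A \emph{Poisson monomial} of length $N$ is an expression built from $N$ of the $b_i^{(n)}$ by products and brackets. Let $\mc P_N$ be the $\Gamma'$-span of the Poisson monomials of length $N$.

\begin{lem}\label{lem:leading}
Let $\nu\in\Lambda$ and $f\in R_0^{\sW'_\nu}$. There is an element $L_{\nu,f}\in\mc P_{|\nu|}$ whose $\nu$-component is $fm_\nu$, and whose support consists of elements of $\sW'\nu$ and elements smaller than $\nu$.
\end{lem}
\begin{proof}
Consider the ordinary quiver gauge theory of type $\I$ with gauge group $\prod_iGL(|\J_i|)$ and framing of dimension $d\gg0$ at every node. Its Weyl group is $\mathfrak S$, and its Cartan coordinates $\tilde w_a$, $a\in\J$, are independent. We mark its objects with tildes and put $\tilde x_a=\tilde m_{\epsilon_a}$. Then \eqref{brackets} holds for all $a\ne b$, and \eqref{rho} holds for all $\nu\in\bN^\J$.

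By \cite[Corollary B.28]{BFN19}, see also \cite{Wee19}, the coordinate ring of this Coulomb branch is generated as a Poisson algebra by $\tilde\Gamma=\bC[\tilde w]^{\mathfrak S}$ and the elements
\[
\tilde b_i^{(n+1)}=\sum_{a\in\J_i}\tilde w_a^n\,\tilde m_{\epsilon_a},\qquad \sum_{a\in\J_i}\tilde w_a^n\,\tilde m_{-\epsilon_a}.
\]
Shift the grading by a character of the cocharacter lattice so that $\deg\tilde x_a=1$. The bracket has degree $-1$, all generators have positive degree, and the degrees of the last family grow with $d$. For a homogeneous $\tilde f\in\bC[\tilde w]^{\mathfrak S_\nu}$, the degree of $\tilde M_{\nu,\tilde f}$ is independent of $d$, by \eqref{rho}. So for large $d$ the last family is not needed to express this element.

The bracket of a power sum in $\tilde\Gamma$ with some $\tilde b_i^{(n)}$ is a multiple of some $\tilde b_i^{(n')}$. Hence
\[
\tilde M_{\nu,\tilde f}=\sum_k\gamma_k(\tilde w)\,Q_k(\tilde b),
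\]
with $\gamma_k\in\tilde\Gamma$ and Poisson monomials $Q_k$. By homogeneity we may take all $Q_k$ of length $|\nu|$. Put $L=\sum_k\gamma_k(w)Q_k(b)\in\mc P_{|\nu|}$.

Let $Q$ be a Poisson monomial of length $N$. Then $Q(\tilde b)=\sum_{|\kappa|=N}Q_\kappa(\tilde w)\tilde x^\kappa$, where $Q_\kappa$ is a rational function of the $\tilde w_a$ with $\kappa_a>0$. We claim that
\[
Q(b)=\sum_{\kappa\in\Lambda,\ |\kappa|=N}Q_\kappa(w)x^\kappa+(\text{terms with }|\kappa|<N).
\]
This follows by induction on $N$. A product or bracket contributes only to the last summand if it involves some $\bar\psi_i$, or both $x_a$ and $x_{-a}$. All other contributions are computed by \eqref{brackets} in the same way in the two algebras.

So the part of $L$ with $|\kappa|=|\nu|$ is supported in the convex hull of $\mathfrak S\nu$. Points of this hull outside $\mathfrak S\nu$ are smaller than $\nu$, and $\mathfrak S\nu\cap\Lambda=\sW'\nu$. By \eqref{rho}, the $\nu$-component of $L$ is a nonzero constant times $\tilde f(w)m_\nu$.

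Finally, $R_0^{\sW'_\nu}$ is generated by the power sums over the sets $\{a\in\J_i\mid\nu_a=l\}$, $l>0$, and over the sets $\{a\in\J_i\mid\nu_a=\nu_{-a}=0\}$. The latter are linear combinations of the former and of power sums over $\J_i$. So $\tilde f\mapsto\tilde f(w)$ maps onto $R_0^{\sW'_\nu}$.
\end{proof}

Let $\mc C_0^{\le N}$ and $\mc C_\hbar^{\le N}$ consist of the elements supported on $|\kappa|\le N$. They are spanned by the $M_{\nu,f}$ with $|\nu|\le N$.

\begin{prop}\label{prop:finite}
The space $\mc C_0^{\le N}$ is the sum of the spaces $\mc P_{N'}M_{\varpi,g}$, where all $\varpi_a\le1$, $g\in R_0^{\sW_\varpi}$ and $N'+|\varpi|\le N$. If $\mathsf O=\varnothing$, then $\mc C_0^{\le N}=\sum_{N'\le N}\mc P_{N'}$.
\end{prop}
\begin{proof}
By induction, it suffices to produce each $M_{\nu,f}$ modulo terms smaller than $\nu$. If $\mathsf O=\varnothing$, then $\sW=\sW'$ and we can use $L_{\nu,f}$.

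In general put $\varpi_a=\min(\nu_a,1)$ and $\nu'=\nu-\varpi$. No root or weight takes values of opposite signs on $\nu'$ and $\varpi$, so $m_{\nu'}m_\varpi=m_\nu$. Consider $L_{\nu',f'}M_{\varpi,g}$. Let $\kappa'$ and $\kappa$ be in the supports of the two factors, and suppose that $\kappa'+\kappa$ is not smaller than $\nu$. Then $|\kappa'|=|\nu'|$, $|\kappa|=|\varpi|$, and no cancellation occurs in their sum. It follows that $\kappa\in\sW\varpi$ and
\[
\|\kappa'+\kappa\|^2\le\|\nu'\|^2+2|\nu'|+\|\varpi\|^2=\|\nu\|^2 .
\]
Equality must hold. It forces $\kappa'\in\sW'\nu'$, and $\kappa_a=1$ whenever $\kappa'_a>0$. So $\kappa'+\kappa$ lies in $\sW\nu$ and determines $\kappa'$ and $\kappa$. Thus the product equals $M_{\nu,f'g}$ modulo smaller terms.

It remains to see that the products $f'g$ span $R_0^{\sW_\nu}$. This ring is generated by the power sums over the blocks $\{a\in\J_i\mid\nu_a=l\}$, $l>0$, and by the Weyl group invariants in the remaining variables. The ring $R_0^{\sW'_{\nu'}}$ contains the power sums for $l\ge2$. The ring $R_0^{\sW_\varpi}$ contains their sums over $l\ge1$, and the invariants in the remaining variables.
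\end{proof}

\subsection{Completing the proofs}
There are finitely many $\varpi$, and each $R_0^{\sW_\varpi}$ is finite over $\Gamma'$. So $\mc C_0$ is a finite $\mc P$-module by Proposition \ref{prop:finite}, and $\mc C_0=\mc P$ if $\mathsf O=\varnothing$.

Let $K=\Frac\mc D_0$, so that $\Frac\mc C_0=K^\sW$. By (G2) and \eqref{brackets}, the rule $x_a\mapsto x_{\pi a}$ extends the action of $\sW$ to a Poisson action of $\sW'$ on $K$. Let $K'\subset K^{\sW'}$ be the field generated by $\Gamma'$ and the $b_i^{(n+1)}=\sum w_a^nx_a$ with $n\ge1$. Inverting a Vandermonde matrix gives $K=K'(w)$. So $[K:K']\le|\sW'|$, and $K'=K^{\sW'}$.

In particular $K'$ contains $b_i^{(1)}-\bar\psi_i$. So $\Frac\mc P$ contains $K'(\bar\psi_i\mid i\in\I)=K^{\sW''}$, where $\sW''\subset\sW'$ is the common stabilizer of the $\bar\psi_i$. This is a Poisson subfield containing the generators of $\mc P$. Hence $\Frac\mc P=K^{\sW''}$. By (G3), $\bar\psi_i\ne0$ exactly when $\theta_i=1$ and $\bw_i=0$, and $\sW''/\sW=\Sigma$.

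By Theorem \ref{thm:symp}, $\mc C_0$ is the integral closure of $\mc P$ in $K^\sW$. So it is stable under $\Sigma$, and $\mc C_0^\Sigma$ is the normalization of $\mc P$. Together with \eqref{P} and Theorem \ref{thm:BDFRT}, this proves Theorem \ref{thm:islice}(1) and the first isomorphism in Theorem \ref{thm:TSTY}.

Let $\mathbf Y\subset\mc C_\hbar$ be the smallest subalgebra which contains $\Gamma'[\bm z,\hbar]$ and the $B_i^{(n)}$ and is closed under $\hbar^{-1}[\,,]$. Its image at $\hbar=1$ is $\Yt^\la_\mu$. A Poisson monomial of length $N$ lifts to a homogeneous element of $\mathbf Y\cap\mc C_\hbar^{\le N}$. The graded $\Gamma'[\bm z,\hbar]$-module $\mc C_\hbar^{\le N}$ is finitely generated, and its reduction modulo $(\bm z,\hbar)$ is $\mc C_0^{\le N}$.

Proposition \ref{prop:finite} and the graded Nakayama lemma now show that $\mc C_\hbar$ is generated as a left $\mathbf Y$-module by finitely many $M_{\varpi,g}$. They also show that $\mc C_\hbar=\mathbf Y$ if $\mathsf O=\varnothing$. Setting $\hbar=1$ proves Theorem \ref{thm:islice}(2) and the second isomorphism in Theorem \ref{thm:TSTY}.

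Finally, let $\mathsf O=\varnothing$. The Gelfand--Tsetlin subalgebra is then $R^\sW$ at $\hbar=1$, so freeness follows from Theorem \ref{thm:basis}. An element commuting with this subalgebra is supported at $0$, and hence lies in it by the same theorem. This completes the proofs of Theorems \ref{thm:islice} and \ref{thm:TSTY}. \qed

\end{document}
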